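\documentclass[twoside,11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}
\newtheorem{hyp}{Hypothesis}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\hG}{\widehat{\mathcal{G}}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\acc}{acc}
\DeclareMathOperator{\diag}{diag}

\title{Computational Limits of Clustering through Planted Clique}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove computational lower bounds for clustering $n$ points drawn from $K$ isotropic Gaussians in $\R^p$. The bounds hold for all polynomial-time algorithms, under the partite bipartite planted clique conjecture. For equally likely clusters with independent Gaussian centers, just above the statistical separation threshold, exhaustive search recovers almost all labels from about $pK$ points. We show that an efficient algorithm needs about $pK^2$ points to recover even a positive fraction of them, and that this many suffice when $p\geq K^2$. At larger separations we allow one additional cluster holding a vanishing fraction of the points. We then show that the squared separation $\sqrt{pK^2/n}\wedge\sqrt p$ required by relaxed $K$-means and single linkage for $p\geq n$ is optimal in polynomial time, up to logarithmic factors. The reduction hides the planted clique instance in the tails of the clusters that it generates itself.
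\end{abstract}

\section{Introduction}

When the number of groups is large, the known efficient clustering methods need much more signal than exhaustive search. Consider $n$ points in $\R^p$, split evenly among $K$ standard Gaussians whose centers are at distance at least $\Delta$. Exact $K$-means recovers most labels once $\Delta^2\gtrsim\log K+\sqrt{pK\log K/n}$ \cite{egv}. The semidefinite relaxation of Peng \& Wei \cite{pengwei}, analyzed by Royer \cite{royer} and by Giraud \& Verzelen \cite{gv}, asks for $\Delta^2\gtrsim K+\sqrt{pK^2/n}$. Royer raised the possibility that this loss reflects a gap between statistical and computational rates, by analogy with block models \cite{chenxu}. Lesieur \textit{et al.} \cite{lesieur} had predicted such a gap, for independent Gaussian centers, from the replica method.

The rigorous evidence for the gap concerns restricted classes of algorithms. Even, Giraud \& Verzelen \cite{egv,egv2} showed that low-degree polynomials fail below $\sqrt{pK^2/n}\wedge\sqrt p$, up to logarithms. Carpentier \& Verzelen \cite{cv} found a further low-degree barrier in moderate dimension. Lower bounds for all efficient algorithms are known for strongly anisotropic mixtures, from lattice problems \cite{clwe}, and for biclustering and sparse mixtures, from planted clique \cite{mawu,bbh,bb}. To our knowledge the literature contains no such bound for the balanced isotropic model.

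There is a specific obstacle. In this model it is easy to \emph{detect} that clusters exist well before it is easy to \emph{find} them, so a reduction cannot map a null graph to pure noise. Kothari, Vempala, Wein \& Xu \cite{kvwx} met the same difficulty with many disjoint planted cliques. Their reduction plants all the cliques but one and hides the last among the uncovered vertices; see also Dughmi \cite{dughmi}. It breaks down when every vertex belongs to a clique, since the last clique is then the complement of the others. They leave that case open. A balanced mixture has the same feature: every point belongs to a cluster.

In this work we overcome the obstacle for Gaussian mixtures with $\Delta^2$ between $4\log K$ and $16\log K$, a range that starts at the statistical threshold. There, a mixture of well-separated clusters contains a substantial pure noise component, made of points whose noise conceals their center. A reduction can extract this component and hide a cluster inside it. This gives a lower bound of $pK^2$ on the sample size, for the prior of \cite{lesieur}, and we match it with an algorithm. The same reduction covers all larger separations if the model has one background cluster. It then shows that the condition of \cite{royer} cannot be improved in polynomial time, beyond logarithms, when $p\geq n$ and $K\leq\sqrt n$.

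\medskip\noindent\textbf{Notation.} We write $[n]=\{1,\dots,n\}$, $|\cdot|_2$ for the Euclidean norm and $|\cdot|_{op}$ for the operator norm. The measure $\gamma$ is $\cN(0,I_p)$, and $\bar\Phi$ is the standard normal tail. A \emph{standard} matrix has independent $\cN(0,1)$ entries. Limits are taken as $n\to\infty$, inequalities are meant for $n$ large enough, and $C$ denotes constants that do not depend on $n$. A quantity is \emph{negligible} if it is $O(n^{-A})$ for every $A$. An event holds \emph{with overwhelming probability} (w.o.p.) if its complement has negligible probability.

\section{Probabilistic model and hardness assumption}

\begin{definition}
Let $R>0$ and $\pi\in[0,1/2]$. Set $\mu_0=0$ and draw $\mu_1,\dots,\mu_K$ independently from $\cN(0,\frac{R^2}{p}I_p)$. Draw independent labels $z_1,\dots,z_n$ with $\P[z_a=0]=\pi$ and $\P[z_a=k]=(1-\pi)/K$ for $k\in[K]$. We observe
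\begin{equation}\label{model}
X_a=\mu_{z_a}+E_a,\qquad a\in[n],
\end{equation}
where the $E_a$ are independent with law $\gamma$. We write $G_k=\{a:z_a=k\}$ and $m=n/K$. The model is \emph{balanced} if $\pi=0$. Otherwise $G_0$ is called the \emph{background cluster}.
\end{definition}

All parameters may depend on $n$, in the following range.

\begin{hyp}\label{hyp:range}
For some fixed $\alpha\in(0,1)$, we have $n^\alpha\leq K\leq n^{1-\alpha}$ and $n^\alpha\leq p\leq n^{1/\alpha}$.
\end{hyp}

Then w.o.p.\ the clusters $G_1,\dots,G_K$ all have size $(1+o(1))(1-\pi)m$. Their centers have norm $(1+o(1))R$, and their squared mutual distances are $(2+o(1))R^2$. Our lower bounds for this model therefore also apply to any algorithm with a guarantee for all centers and partitions with these sizes and separations.

An estimator outputs a partition $\hG=\{\widehat G_j\}$ of $[n]$ into any number of groups. Its \emph{accuracy} is
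\[
\acc(\hG)=\frac1n\max\sum_{k}|G_k\cap\widehat G_{j(k)}|,
\]
where the maximum runs over the partial matchings $k\mapsto j(k)$ between $[K]$ and the groups of $\hG$. Algorithms may be randomized and know all the parameters. As is usual for reductions to Gaussian problems, we count real arithmetic and Gaussian sampling at unit cost.

\begin{definition}
Let $N=bL$, and split $[N]$ into $b$ consecutive blocks of length $L$. Under $\P_0$, the matrix $A\in\{0,1\}^{N\times p}$ has independent fair entries. Under $\P_1$, we also choose one row uniformly in each block and a uniform set $J$ of $s$ columns, all independently. The entries in the chosen rows and columns are set to $1$.
\end{definition}

\begin{hyp}[Partite bipartite planted clique]\label{hyp:pc}
Suppose that $N$ and $p$ are polynomial in one another, $b=o(\sqrt N)$ and $s=o(\sqrt p)$. Then every polynomial-time test satisfies $\P_1[\mathrm{reject}]-\P_0[\mathrm{reject}]\to0$.
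\end{hyp}

This is the $k$-\textsc{bpc} conjecture of Brennan \& Bresler \cite[Section 2]{bb}, who also derive it from its hypergraph analogue. It is a variant of the ordinary planted clique conjecture, and we do not claim that it follows from the latter. Hypothesis~\ref{hyp:range} is in force throughout. Hypothesis~\ref{hyp:pc} is used only for the lower bounds.

\section{The computational threshold of balanced mixtures}

Suppose for a moment that the centers are known, and project a point on their directions. Its own center gives a score close to $R+\cN(0,1)$. The largest of the other scores is close to $\sqrt{2\log K}$. Classification thus becomes possible when $R$ crosses $\sqrt{2\log K}$, and we parametrize the problem by the excess $t$ over this value. Our main result gives the number of points needed when the centers are unknown.

\begin{theorem}\label{thm:main}
Let $\pi=0$ and $R=\sqrt{2\log K}+t$, with $0\leq t\leq(1-\alpha)\sqrt{2\log K}$.
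\begin{enumerate}
\item[(i)] Under Hypothesis~\ref{hyp:pc}, every polynomial-time estimator satisfies $\E[\acc(\hG)]\to0$ if
\begin{equation}\label{hard1}
n\leq \frac{pK^2\,e^{-t^2/2}}{\log^{28}n}.
\end{equation}
\item[(ii)] If $t\to\infty$ and $n\geq pK\log^2n$, some estimator satisfies $\E[\acc(\hG)]\to1$.
\item[(iii)] If $t\to\infty$, $p\geq K^2$ and $n\geq pK^2\log^{10}n$, some polynomial-time estimator satisfies $\E[\acc(\hG)]\to1$.
\end{enumerate}
\end{theorem}

We have not tried to optimize the powers of $\log n$.

\medskip\noindent\textbf{Optimality.} Let $t\to\infty$ with $t^2=O(\log\log n)$, so that $\Delta^2=(4+o(1))\log K$. Up to logarithmic factors, $pK$ points suffice without computational constraints, whereas polynomial time requires $pK^2$ points. For $p\geq K^2$ the second threshold is attained. The transition is abrupt: the best accuracy in polynomial time goes from $o(1)$ to $1-o(1)$. The boundary $n=pK^2$ is, up to logarithms, the spectral threshold $R^4=pK^2/n$ predicted in \cite{lesieur}. For smaller $p$ part (i) still holds, but we do not claim that it is tight; the results of \cite{cv} indicate that another barrier takes over.

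For a fixed $\beta\in(0,1)$ and $t=\beta\sqrt{2\log K}$, we have $\Delta^2=(4+o(1))(1+\beta)^2\log K$. The problem is then solvable but hard for
\[
pK^{1+o(1)}\leq n\leq pK^{2-\beta^2-o(1)}.
\]
So there is a polynomial gap at $\Delta^2\sim c\log K$ for every $c\in(4,16)$.

\medskip\noindent\textbf{Hiding a cluster in the tails of the others.} The centers are exchangeable, so it is enough to show that $G_1$ cannot be found. The reduction draws $\mu_2,\dots,\mu_K$ itself. The mixture $Q$ of these $K-1$ Gaussians is almost singular with respect to $\gamma$ when $t\to\infty$. Nevertheless we show that, up to a negligible error,
\begin{equation}\label{decomp}
Q=\eps\gamma+(1-\eps)Q',\qquad \eps=e^{-t^2/2}/\log^7n,
\end{equation}
for a probability measure $Q'$. The reason is that a typical pure noise vector has a score close to $\sqrt{2\log K}$ with some center. This is the extreme value effect behind the random energy model \cite{derrida}. Once the part $Q'$ is set aside, what remains is a pool of about $\eps n$ pure noise points together with $G_1$. We produce that pool from the planted clique instance.

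A second difficulty is that $G_1$ shifts the empirical mean of the pool by a detectable amount. We resolve it by sampling in advance some weak side information on $G_1$ and $\mu_1$. Given this information, what is left of the signal is centered, and can be generated from the planted clique instance.

\section{Extension to all separations}

When $\Delta^2$ exceeds $16\log K$, the tails are too thin for \eqref{decomp} to be useful. A background cluster can then play their role.

\begin{theorem}\label{thm:all}
Assume Hypothesis~\ref{hyp:pc} and $\pi K\to\infty$. Every polynomial-time estimator satisfies $\E[\acc(\hG)]\to0$ if
\begin{equation}\label{hard2}
R^2\leq\frac1{\log^9n}\left(\sqrt{\frac{\pi pK^2}{n}}\wedge\sqrt p\right).
\end{equation}
\end{theorem}

The obstruction is computational, as the next result shows.

\begin{proposition}\label{prop:stat}
If $R^2\big/\big(\log n+\sqrt{pK\log n/n}\big)\to\infty$, some estimator satisfies $\E[\acc(\hG)]\geq1-\pi-o(1)$.
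\end{proposition}

\noindent\textbf{Optimality of relaxed $K$-means.} Take $\pi=1/\log n$. There are $K+1$ clusters, the smallest has size $(1+o(1))n/K$, and the minimal squared separation is $\Delta^2=(1+o(1))R^2$. The guarantee of \cite[Theorem 1]{royer} depends on the cluster sizes only through the smallest one. Here it gives exact recovery for $\Delta^2\gtrsim K+\sqrt{pK^2/n}$. Single linkage gives exact recovery for $\Delta^2\gtrsim\sqrt{p\log n}+\log n$ \cite{egv}. When $p\geq n$, exact recovery is therefore possible in polynomial time if
\[
\Delta^2\gtrsim\sqrt{pK^2/n}\wedge\sqrt{p\log n}.
\]
By Theorem~\ref{thm:all}, a polylogarithmic factor below this value no efficient algorithm recovers a positive fraction of the labels. The semidefinite program is optimal for $K\leq\sqrt n$, and single linkage is optimal for $K\geq\sqrt n$. By Proposition~\ref{prop:stat}, the price of efficiency in $\Delta^2$ is $\sqrt{K\wedge(n/K)}$, up to logarithms.

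\section{Conclusion}

Under a planted clique conjecture, we showed that clustering a balanced isotropic Gaussian mixture has a statistical-computational gap. At the statistical separation threshold, and for $p\geq K^2$, we located the computational sample size up to logarithms. With a vanishing background cluster, we obtained the optimal polynomial-time separation for all $p\geq n$.

One case remains open: a balanced mixture with $\Delta^2\geq16\log K$. Our method does not reach it, because the known clusters no longer supply a pool larger than the hidden one. For that case the evidence is still that of low-degree polynomials \cite{egv,egv2}.

\appendix
\section*{Appendix}

\section{Intermediate results}

\subsection{A generic lower bound}

Let $w_1=(1-\pi)/K$. Given the centers, let $Q$ be the law of $X_a$ conditionally on $z_a\neq1$. It depends only on $\mu_2,\dots,\mu_K$, and its density with respect to $\gamma$ is
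\[
f(x)=\frac1{1-w_1}\Big(\pi+w_1\sum_{k=2}^Ke^{\langle x,\mu_k\rangle-|\mu_k|_2^2/2}\Big).
\]

\begin{theorem}\label{thm:generic}
Assume Hypothesis~\ref{hyp:pc}. Let $\eps\in(0,1/2]$ be such that $\eps K\to\infty$ and $\E[\gamma(f<\eps)]$ is negligible. Suppose that
\begin{equation}\label{generic}
R^2\leq\frac{\Lambda}{\log^9n},\qquad\text{where}\quad\Lambda:=\sqrt{\frac{\eps pK^2}{n}}\wedge\sqrt p .
\end{equation}
Then every polynomial-time estimator satisfies $\E[\acc(\hG)]\to0$.
\end{theorem}

\begin{lemma}\label{lem:tails}
In the setting of Theorem~\ref{thm:main}, $\E[\gamma(f<\eps)]$ is negligible for $\eps=e^{-t^2/2}/\log^7n$.
\end{lemma}

\subsection{Generating the pool}

In this subsection we work under the assumptions of Theorem~\ref{thm:generic}. The pool will hold a fraction $w$ of the sample, and $G_1$ a fraction $\rho$ of the pool, where
\[
w=w_1+(1-w_1)\eps\in[\eps,2\eps],\qquad\rho=\frac{w_1}{w}\leq\frac1{\eps K}\to0 .
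\]
We use the planted clique problem with parameters
\[
b=\Big\lfloor\frac{\sqrt{\eps n}}{\log n}\Big\rfloor,\qquad L=\Big\lceil\frac{4\eps n}{b}\Big\rceil,\qquad N=bL\in[4\eps n,5\eps n],\qquad s=\Big\lfloor\frac{\sqrt p}{\log n}\Big\rfloor .
\]
Since $\eps n\geq m\geq n^\alpha$, Hypothesis~\ref{hyp:pc} applies to them. Finally, let $T=\lceil\log n\rceil$ and $D=2T+1\leq3\log n$.

The first lemma turns an uncentered rank-one signal into a centered one. Its proof is inspired by the conditioning technique used to analyze message passing \cite{bolt,bm}.

\begin{lemma}\label{lem:side}
Let $v\in\{0,1\}^N$ have independent Bernoulli$(\rho)$ entries, and let $\mu\sim\cN(0,\frac{R^2}pI_p)$ be independent of $v$. From $(v,\mu)$ and fresh randomness, one can generate in polynomial time a transcript $\cF$ that determines $S\in\R^{N\times p}$, $q\in[0,1]^N$, $\nu\in\R^p$ and $\sigma^2\leq R^2/p$, with the following properties.
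\begin{enumerate}
\item[(a)] Given $\cF$, the variables $v_1,\dots,v_N,\mu$ are independent, with $v_i\sim\mathrm{Bernoulli}(q_i)$ and $\mu\sim\cN(\nu,\sigma^2I_p)$.
\item[(b)] W.o.p., $\max_iq_i\leq3\rho$.
\item[(c)] If $Z$ is an independent standard matrix, the laws of
\[
\big(v,\ \mu,\ S+(v-q)(\mu-\nu)^T+Z/\sqrt D\big)\qquad\text{and}\qquad\big(v,\ \mu,\ v\mu^T+Z\big)
\]
are at negligible total variation distance.
\end{enumerate}
\end{lemma}

The second lemma produces the centered signal, together with an independent copy used for validation. It combines known devices: rejection kernels and Gaussian cloning \cite{mawu,bbh}, and dense Bernoulli rotations \cite{bb}.

\begin{lemma}\label{lem:gen}
There are a number $R_*$ with $R_*^2\geq\Lambda/(18\log^7n)$ and a polynomial-time map with the following properties. Given $A$, $q\in[0,3\rho]^N$ and $\sigma^2\leq R^2/p$, it outputs $Y,Y'\in\R^{N\times p}$.
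\begin{enumerate}
\item[(a)] Under $\P_0$, the matrices $Y$ and $Y'$ are independent and standard.
\item[(b)] Under $\P_1$, up to a total variation error that is negligible uniformly in $(q,\sigma)$,
\[
Y=(v-q)u^T+Z,\qquad Y'=(v-q)u_*^T+Z'.
\]
Here $v_1,\dots,v_N,u,u_*,Z,Z'$ are independent, $v_i\sim\mathrm{Bernoulli}(q_i)$, $u\sim\cN(0,D\sigma^2I_p)$, $|u_*|_2=R_*$, and $Z,Z'$ are standard.
\end{enumerate}
\end{lemma}

\section{Main proofs}

We write $u_0=\sqrt{2\log K}$ and $\eta=\log n/\sqrt p$. The standard facts (C1)--(C6) are collected in Appendix~\ref{app:facts}.

\subsection{Proofs of Theorem \ref{thm:main}(i) and Theorem \ref{thm:all}}

For Theorem~\ref{thm:all}, we have $f\geq\pi$ everywhere, so Theorem~\ref{thm:generic} applies with $\eps=\pi$.

For Theorem~\ref{thm:main}(i), take $\eps$ from Lemma~\ref{lem:tails}. Then $\eps K\geq K^{1-(1-\alpha)^2}/\log^7n\to\infty$. By \eqref{hard1},
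\[
\frac{\eps pK^2}{n\log^{18}n}\geq\log^3n\geq R^4,
\]
since $R^2\leq8\log n$. We also have $R^2\leq\sqrt p/\log^9n$. Hence \eqref{generic} holds. \qed

\subsection{Proof of Theorem \ref{thm:generic}: the reduction}

Fix a polynomial-time estimator and a constant $c\in(0,1)$. Say that $G_k$ is \emph{found} if some group of $\hG$ satisfies
\[
|G_k\cap\widehat G_j|\geq cm\qquad\text{and}\qquad|\widehat G_j|\leq m/c .
\]

\noindent\underline{Reduction to one cluster.} W.o.p., $|G_k|\leq2m$ for all $k\in[K]$. Consider an optimal matching in the definition of the accuracy. At most $cK$ of its groups have more than $m/c$ points. A cluster that is neither found nor matched to such a group contributes at most $cm$. Hence $\acc(\hG)\leq3c+\frac2K\,\#\{k\in[K]:G_k\text{ is found}\}$. The joint law of $(X,G_1,\dots,G_K)$ is invariant under permutations of the clusters, so
\[
\E[\acc(\hG)]\leq3c+2\,\P[G_1\text{ is found}]+o(1).
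\]
As $c$ is arbitrary, it suffices to prove that $\P[G_1\text{ is found}]\to0$.

\medskip\noindent\underline{The test.} Given the matrix $A$, we proceed as follows.
\begin{enumerate}
\item Draw an auxiliary pair $(v,\mu)$ and a transcript $\cF$ as in Lemma~\ref{lem:side}. Keep $\cF$ and discard the pair. If $\max_iq_i>3\rho$, accept.
\item Apply Lemma~\ref{lem:gen} to $(A,q,\sigma^2)$, and set $W=S+Y/\sqrt D$.
\item Draw $\mu_2,\dots,\mu_K$. Independently for each $a\in[n]$, do the following. With probability $w_1$, mark $a$. Otherwise draw $X_a$ from $Q$, and mark $a$ with probability $1\wedge(\eps/f(X_a))$.
\item If more than $N$ indices are marked, accept. Otherwise, for the $i$-th marked index $a$, let $X_a$ be the $i$-th row of $W$.
\item Run the estimator on $X_1,\dots,X_n$. Let $I_j\subset[N]$ be the set of rows of $W$ placed in $\widehat G_j$. Reject if, for some nonempty $I_j$,
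\[
\Psi_j:=\frac1{|I_j|}\Big|\sum_{i\in I_j}Y_i'\Big|_2^2\geq p+\sqrt p\log n .
\]
\end{enumerate}
This takes polynomial time. The estimator is stopped if it exceeds its time bound.

\medskip\noindent\underline{Under $\P_0$.} By Lemma~\ref{lem:gen}(a), $Y'$ is standard and independent of the sets $I_j$. Given these sets, each $\Psi_j$ is a $\chi^2_p$ variable, and there are at most $n$ of them. By (C1), the probability of rejection is negligible.

\medskip\noindent\underline{Under $\P_1$: the law of the sample.} Let $v$ and $u$ be as in Lemma~\ref{lem:gen}(b), and put $\mu_1=\nu+u/\sqrt D$. Given $\cF$, the pair $(v,\mu_1)$ has exactly the conditional law in Lemma~\ref{lem:side}(a). So $(\cF,v,\mu_1)$ has the joint law of that lemma, and
\[
W=S+(v-q)(\mu_1-\nu)^T+Z/\sqrt D .
\]
By Lemma~\ref{lem:side}(b) and (c), we may assume, up to a negligible error, that $\mu_1$ has its prior law and that, given $\mu_1$, the pairs $(W_i,v_i)$ are independent with law
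\[
\Pi=(1-\rho)P_0+\rho P_1,\qquad P_0=\gamma\otimes\delta_0,\quad P_1=\cN(\mu_1,I_p)\otimes\delta_1 .
\]
Define $G_1$ as the set of marked indices that receive a row $i$ with $v_i=1$.

Condition on all the centers, and let $\delta=\int(\eps-f)_+\,d\gamma\leq\gamma(f<\eps)$. An index is marked with probability $w-(1-w_1)\delta\leq2\eps$. Since $N\geq4\eps n\geq n^\alpha$, w.o.p.\ at most $N$ indices are marked. Up to this event, the pairs $(X_a,\mathbf 1\{a\in G_1\})$ are independent with law
\[
(1-w_1)(f-\eps)_+P_0+\big(w-(1-w_1)\delta\big)\Pi .
\]
We have $w\rho=w_1$ and $w(1-\rho)=(1-w_1)\eps$. So in model \eqref{model} their law is
\[
(1-w_1)fP_0+w_1P_1=(1-w_1)(f-\eps)P_0+w\Pi .
\]
The difference between the two is $(1-w_1)[(\eps-f)_+P_0-\delta\Pi]$, so their total variation distance is at most $\delta$. As $n\E[\delta]$ is negligible, the simulated pair $(X,G_1)$ is at negligible distance from that of model \eqref{model}. In particular, $G_1$ is found with the same probability in both, up to $o(1)$.

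\medskip\noindent\underline{Under $\P_1$: validation.} Suppose that $G_1$ is found by $\widehat G_j$. Since $\rho\to0$,
\[
\sum_{i\in I_j}(v_i-q_i)\geq cm-3\rho m/c\geq cm/2 .
\]
The noise $Z'$ is independent of everything used to build $I_j$. Conditionally on all the other variables, $\Psi_j$ is therefore a noncentral $\chi^2_p$ variable, with parameter
\[
\kappa=\frac{R_*^2}{|I_j|}\Big(\sum_{i\in I_j}(v_i-q_i)\Big)^2\geq\frac{c^3mR_*^2}{4}\geq\frac{c^3\sqrt p\,(m\wedge\sqrt{\eps n})}{72\log^7n}\geq\frac{c^3\sqrt p\;n^{\alpha/2}}{72\log^7n}.
\]
Its mean is $p+\kappa$ and its variance is $2p+4\kappa$. By Chebyshev's inequality, the test rejects with conditional probability $1-o(1)$.

We have shown that $\P_1[\mathrm{reject}]-\P_0[\mathrm{reject}]\geq\P[G_1\text{ is found}]-o(1)$. By Hypothesis~\ref{hyp:pc}, the left-hand side tends to $0$. \qed

\subsection{Proof of Lemma \ref{lem:tails}: pure noise inside the mixture}

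Let $x\sim\gamma$ be independent of the centers. We must show that $f(x)\geq\eps$ w.o.p. By (C1), w.o.p.\ $|x|_2^2\geq(1-\eta)p$ and $|\mu_k|_2^2\leq(1+\eta)R^2$ for all $k$.

Given $x$, the variables $\langle x,\mu_k\rangle$ are independent with law $\cN(0,R^2|x|_2^2/p)$. Let $u_1=\sqrt{2\log K-6\log\log n}$. Then
\[
(K-1)\bar\Phi(u_1)\geq\frac{K-1}{3u_1}\,e^{-u_1^2/2}=\frac{K-1}{K}\cdot\frac{\log^3n}{3u_1}\geq\log^2n .
\]
So, except with conditional probability $e^{-\log^2n}$, some $k\geq2$ satisfies $\langle x,\mu_k\rangle\geq Ru_1|x|_2/\sqrt p$.

Keep only this term in $f$. Since $R^2\eta\to0$ and $1/K=e^{-u_0^2/2}$, we get w.o.p.
\[
\log f(x)\geq-\frac{u_0^2}2+Ru_1-\frac{R^2}2-o(1)=-\frac{t^2}2-R(u_0-u_1)-o(1).
\]
Finally $R\leq2u_0$, so $R(u_0-u_1)\leq12u_0\log\log n/(u_0+u_1)=(6+o(1))\log\log n$. \qed

\subsection{Proof of Lemma \ref{lem:side}: side information}

\noindent\underline{Construction.} Set $q^{-1}=0$, $q^0=\rho1_N$, $\nu^{-1}=0$ and $\sigma_{-1}^2=R^2/p$. Let $Z_r,Z_r'$ be independent standard matrices. For $r=0,\dots,T-1$, perform two steps.
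\begin{itemize}
\item With $d^r=q^r-q^{r-1}$, append to the transcript
\[
U_r=d^r(\mu-\nu^{r-1})^T+Z_r/\sqrt D .
\]
Let $\nu^r$ be the conditional mean of $\mu$ given the transcript so far.
\item With $e^r=\nu^r-\nu^{r-1}$, append to the transcript
\[
V_r=(v-q^r)(e^r)^T+Z_r'/\sqrt D .
\]
Let $q^{r+1}$ be the conditional mean of $v$ given the transcript so far.
\end{itemize}
Put $S=\sum_r(U_r+V_r)$, $q=q^T$ and $\nu=\nu^{T-1}$.

\medskip\noindent\underline{Property (a).} Given the past, the likelihood of $U_r$ is a spherical Gaussian function of $\mu$ alone. The likelihood of $V_r$ is a product of functions of the single entries $v_i$. So the posterior remains a product at every step.

After $U_r$, the posterior law of $\mu$ is $\cN(\nu^r,\sigma_r^2I_p)$, with $\sigma_r^{-2}=\sigma_{r-1}^{-2}+D|d^r|_2^2$. After $V_r$, the log-odds of $v_i=1$ increase by
\[
\lambda_i^r=a_r\big(v_i-\tfrac12\big)+\sqrt{a_r}\,\xi_i^r,\qquad a_r:=D|e^r|_2^2,
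\]
where $\xi_i^r\sim\cN(0,1)$. These updates are explicit functions of the transcript. This proves (a), with $\sigma=\sigma_{T-1}$.

\medskip\noindent\underline{The increments contract.} Given the transcript before $U_r$, the vector $e^r$ has law $\cN(0,(\sigma_{r-1}^2-\sigma_r^2)I_p)$. Moreover
\[
\sigma_{r-1}^2-\sigma_r^2=\sigma_{r-1}^2\sigma_r^2D|d^r|_2^2\leq DR^4|d^r|_2^2/p^2 .
\]
Hence w.o.p., for all $r$ and $i$,
\begin{equation}\label{good}
a_r\leq\frac{2D^2R^4}{p}|d^r|_2^2\qquad\text{and}\qquad|\xi_i^r|\leq\log n .
\end{equation}
We work on this event. By \eqref{generic},
\[
\theta:=\frac{\rho^2NR^4}{p}\leq\frac{5nR^4}{\eps pK^2}\leq\frac5{\log^{18}n}.
\]
We claim that $a_r\leq(\log n)^{-15-r}$ for all $r<T$. First, $|d^0|_2^2=\rho^2N$, so $a_0\leq2D^2\theta\leq\log^{-15}n$.

Suppose that the claim holds up to $r$. Then $|\lambda_i^{r'}|\leq2\sqrt{a_{r'}}\log n$ for $r'\leq r$, and these bounds sum to at most $1$. So the log-odds stay within $1$ of their initial value. On that interval, the logistic function and its derivative are at most $3\rho$. Therefore
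\begin{equation}\label{contract}
\max_iq_i^{r+1}\leq3\rho\qquad\text{and}\qquad|d^{r+1}|_2^2\leq36\rho^2Na_r\log^2n .
\end{equation}
With \eqref{good}, this gives $a_{r+1}\leq72D^2\theta a_r\log^2n\leq a_r/\log n$, which proves the claim.

Now take $r=T-1$ in \eqref{contract}, with $d^T=q^T-q^{T-1}$. We obtain (b), and also $|d^T|_2^2\leq N(\log n)^{-T}$, which is negligible.

\medskip\noindent\underline{Property (c).} Let $M_r=(v-q^{r-1})(\mu-\nu^{r-1})^T$. Then $M_0=v\mu^T$, and
\[
M_r-M_{r+1}=d^r(\mu-\nu^{r-1})^T+(v-q^r)(e^r)^T,\qquad M_T=(v-q)(\mu-\nu)^T+d^T(\mu-\nu)^T .
\]
Summing over $r$ gives
\[
S+(v-q)(\mu-\nu)^T+\frac Z{\sqrt D}=v\mu^T+\frac{Z+\sum_r(Z_r+Z_r')}{\sqrt D}-d^T(\mu-\nu)^T .
\]
The middle term on the right is a normalized sum of $D$ independent standard matrices. It is standard and independent of $(v,\mu)$.

Condition on everything except $Z$. By (C2), deleting the last term changes the law by at most $\sqrt D\,|d^T|_2|\mu-\nu|_2$ in total variation. W.o.p.\ $|\mu-\nu|_2\leq2R$ and $|d^T|_2$ is negligible, which proves (c). \qed

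\subsection{Proof of Lemma \ref{lem:gen}: from the graph to a centered signal}

\noindent\underline{Gaussian entries.} Let $\tau=1/\log n$, and let $\varphi$ be the standard normal density. Let $g_1$ be the density of $\cN(\tau,1)$ conditioned on the set $\{x:\varphi(x-\tau)\leq\frac32\varphi(x)\}$. This set contains $(-\infty,0.4\log n]$, so its complement has negligible probability. Hence $g_1\leq2\varphi$, and $g_0=2\varphi-g_1$ is a density. Both can be sampled by rejection from $\varphi$.

Replace each entry $A_{ij}$ by an independent draw from $g_{A_{ij}}$. A fair bit becomes exactly $\cN(0,1)$. A planted bit becomes $\cN(\tau,1)$, up to a negligible error. Consider the $L\times p$ block $B_\ell$ of the result, for $\ell\in[b]$. It is standard under $\P_0$. Under $\P_1$ it is a standard matrix with $\tau1_J^T$ added to the planted row $i_\ell$.

\medskip\noindent\underline{Spreading the planted rows.} For each block, draw an $L\times L$ matrix $H_\ell$ with independent entries. In the row that corresponds to $i\in[N]$, the entries have the law of $\mathrm{Bernoulli}(q_i)-q_i$. Let $h^2=(1+\rho L)\log^3n$. By (C3),
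\[
\P[|H_\ell|_{op}>h]\leq2L\exp\Big(-\frac{h^2/2}{3\rho L+h/3}\Big)\leq2L\exp\big(-\tfrac34\log^{3/2}n\big),
\]
which is negligible. If some $|H_\ell|_{op}$ exceeds $h$, output two independent standard matrices. Otherwise replace $B_\ell$ by
\[
h^{-1}H_\ell B_\ell+\big(I_L-h^{-2}H_\ell H_\ell^T\big)^{1/2}\widetilde Z_\ell,
\]
with $\widetilde Z_\ell$ a fresh standard matrix. Call $B$ the resulting $N\times p$ matrix.

Given the matrices $H_\ell$, the noise in $B$ is standard. Under $\P_1$, the mean of $B$ is $\frac\tau h(v-q)1_J^T$, where $v-q$ is obtained by stacking column $i_\ell$ of $H_\ell$ over all $\ell$. The indices $i_\ell$ are independent of the $H_\ell$. So the $v_i$ are independent Bernoulli$(q_i)$ variables, independent of $J$.

\medskip\noindent\underline{Cloning.} With a fresh standard matrix $\widetilde Z$, set $B'=(B+\widetilde Z)/\sqrt2$ and $Y'=(B-\widetilde Z)/\sqrt2$. Their noises are independent and standard. Under $\P_1$ both have mean $(v-q)u_*^T$, with $u_*=\tau1_J/(\sqrt2h)$.

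We have $L\leq5\sqrt{\eps n}\log n$, so $1+\rho L\leq6\big(1\vee\sqrt{n/(\eps K^2)}\big)\log n$. Therefore
\[
R_*^2:=|u_*|_2^2=\frac{s}{2(1+\rho L)\log^5n}\geq\frac{\Lambda}{18\log^7n}.
\]

\noindent\underline{A Gaussian center.} Draw $\zeta\geq0$ with $\zeta^2\sim D\sigma^2\chi_p^2$. W.o.p.\ $\zeta^2\leq2DR^2$, which is at most $R_*^2$ by \eqref{generic}. If $\zeta>R_*$, replace $\zeta$ by $R_*$. With a Haar orthogonal matrix $O$ and a fresh standard matrix $\widetilde Z'$, set
\[
Y=\Big(\frac\zeta{R_*}B'+\sqrt{1-\zeta^2/R_*^2}\;\widetilde Z'\Big)O .
\]
Given $(\zeta,O)$, the noise in $Y$ is standard and independent of the noise in $Y'$. This proves (a). Under $\P_1$, the mean of $Y$ is $(v-q)u^T$ with $u=\zeta O^Tu_*/R_*$. The direction of $u$ is uniform and independent of $(v,u_*,\zeta)$. So $u\sim\cN(0,D\sigma^2I_p)$ up to a negligible error, which proves (b). \qed

\subsection{Proof of Theorem \ref{thm:main}(ii): exhaustive search}

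Let $\mathcal T$ be the set of $K$-tuples $\phi$ of unit vectors with $|\langle\phi_j,\phi_l\rangle|\leq\eta$ for all $j\neq l$. Let $\omega_k=\mu_k/|\mu_k|_2$. By (C1), w.o.p.\ $\omega\in\mathcal T$ and $\big||\mu_k|_2-R\big|\leq1$ for all $k$. We condition on such centers.

Put $u_2=u_0+t/2$. Say that $\phi$ \emph{covers} $x$ if $\max_j\langle x,\phi_j\rangle\geq u_2$. Let $\widehat\phi\in\mathcal T$ cover as many sample points as possible, and assign $X_a$ to an index $j$ that maximizes $\langle X_a,\widehat\phi_j\rangle$. The tuple $\omega$ fails to cover a given point with probability at most $\bar\Phi(t/2-1)\to0$. So $\widehat\phi$ covers all but $o(n)$ points, in expectation.

Say that $a$ is \emph{misled} by $\phi$ if, for some $j$, we have $\langle X_a,\phi_j\rangle\geq u_2$ and $\langle\omega_{z_a},\phi_j\rangle<3/4$. We bound the probability of this event for fixed $\phi\in\mathcal T$, given $z_a=k$. Write $c_j=\langle\omega_k,\phi_j\rangle$, so that $\langle X_a,\phi_j\rangle\sim\cN(c_j|\mu_k|_2,1)$.
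\begin{itemize}
\item The indices with $c_j\leq1/\log n$ contribute at most $K\bar\Phi(u_0+t/2-1)\to0$.
\item Suppose that $M$ indices have $c_j>1/\log n$. Summing the corresponding $\phi_j$ gives $M/\log n\leq\sqrt{M+M^2\eta}$, so $M\leq2\log^2n$. Each of them with $c_j<3/4$ contributes at most $\bar\Phi(u_2-\frac34(R+1))\leq\bar\Phi(\alpha u_0/4-1)$. This is polynomially small in $n$.
\end{itemize}
Thus the probability of being misled is $o(1)$, uniformly over $\mathcal T$.

For one $j$, the pattern of the two inequalities on the sample is determined by the position of $\phi_j$ relative to $2n$ hyperplanes of $\R^p$. So there are at most $(Cn)^{pK}$ possible sets of misled points. By (C6), the expected maximum over $\mathcal T$ of the fraction of misled points is at most $o(1)+C\sqrt{pK\log n/n}=o(1)$.

A point of $G_k$ that is covered and not misled by $\widehat\phi$ is assigned to an index $j$ with $\langle\omega_k,\widehat\phi_j\rangle\geq3/4$. This relation between $k$ and $j$ is a partial matching. Indeed, two unit vectors that both have inner product at least $3/4$ with a third one have mutual inner product at least $1/8>\eta$. Hence $\E[\acc(\hG)]\to1$. \qed

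\subsection{Proof of Theorem \ref{thm:main}(iii): an efficient estimator}

We combine a spectral projection \cite{vw} with slices of the third moment tensor \cite{hk}. Set aside two batches of $n_1=\lfloor n/\log n\rfloor$ points, which are labeled arbitrarily. Note that $n_1\geq\frac12pK^2\log^9n$. Let $M$ be the $p\times K$ matrix of the centers. Since $p\geq K^2$, (C5) shows that w.o.p.\ $|R^{-2}M^TM-I_K|_{op}\leq\log^{-5}n$. We condition on such centers.

\medskip\noindent\underline{Projection.} We have $\E[X_aX_a^T]=I_p+MM^T/K$. The gap after the $K$-th eigenvalue of this matrix is at least $R^2/(2K)$. By (C5), the empirical second moment of the first batch is w.o.p.\ within $CR^2\sqrt{p/n_1}$ of it.

Let the columns of $U$ be the $K$ leading empirical eigenvectors. By the Davis--Kahan theorem, $UU^T$ is within $CK\sqrt{p/n_1}\leq C\log^{-9/2}n$ of the projection on the span of the centers. Let $V=U^TM$, with columns $\nu_k$. The polar decomposition of $V$ gives an orthogonal matrix $F$, with columns $F_k$, such that
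\begin{equation}\label{polar}
|V-RF|_{op}\leq R\log^{-4}n .
\end{equation}
We condition on this. For the other points, $y_a=U^TX_a$ has law $\cN(\nu_k,I_K)$ given $z_a=k$.

\medskip\noindent\underline{Slices of the third moment.} For $y\in\R^K$, let $\widehat\Theta(y)=\frac K{n_1}\sum_iS_i$, where the sum runs over the second batch and
\[
S_i=\langle y,y_i\rangle(y_iy_i^T-I_K)-yy_i^T-y_iy^T .
\]
Its expectation is $\Theta(y)=\sum_l\langle y,\nu_l\rangle\nu_l\nu_l^T$. Each unit projection of $y_i$ has moments of fixed order bounded by the corresponding power of $CR$, and $|y_i|_2^2\leq CK$ w.o.p. By H\"older's inequality and (C1),
\[
|\E S_i^2|_{op}\leq C|y|_2^2KR^4\qquad\text{and}\qquad\E\max_i|S_i|_{op}^2\leq C|y|_2^2K^3 .
\]
So (C4) gives $\E|\widehat\Theta(y)-\Theta(y)|_{op}^2\leq C|y|_2^2K^3\log^3n/n_1$.

Now let $a$ be outside both batches, with $z_a=k$. Then $\E|y_a|_2^2\leq2K$ and $n_1\geq\frac12K^4\log^9n$. Hence $|\widehat\Theta(y_a)-\Theta(y_a)|_{op}\to0$ in probability.

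Put $c_l=\langle y_a,\nu_l\rangle$. By \eqref{polar}, a union bound and $t\to\infty$, with probability $1-o(1)$,
\[
R(u_0+3t/4)\leq c_k\leq2R^2\qquad\text{and}\qquad\max_{l\neq k}|c_l|\leq R(u_0+t/4).
\]
On this event, \eqref{polar} shows that $\Theta(y_a)$ is within $o(1)$ of $R^2F\diag(c)F^T$. The latter matrix has leading eigenvector $F_k$, with eigengap at least $R^3t/2$. Let $\psi_a$ be a leading unit eigenvector of $\widehat\Theta(y_a)$. By the Davis--Kahan theorem, $\psi_a\psi_a^T-F_kF_k^T\to0$ in probability, uniformly in $k$.

\medskip\noindent\underline{Grouping.} View the matrices $\psi_a\psi_a^T$ as points for the Frobenius norm, and cluster them with a constant-factor approximation algorithm for $K$-means \cite{kanungo}. The centers $F_kF_k^T$ are at mutual distance $\sqrt2$ and have expected cost $o(n)$. So the computed centers also have expected cost $o(n)$.

With probability $1-o(1)$, all but $o(n)$ points are then within $1/4$ of both their true center and their computed center. So all but $o(K)$ true centers have a computed center within $1/2$. A computed center can be this close to only one true center, and there are at most $K$ computed centers. Hence all but $o(K)$ true centers have exactly one. This gives $\E[\acc(\hG)]\to1$. \qed

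\subsection{Proof of Proposition \ref{prop:stat}}

Fix $\delta\in(0,1/3)$ and let $m'=\lfloor(1-\delta)(1-\pi)m\rfloor$. For a set $I$ of $m'$ indices, let $x_k(I)=|I\cap G_k|/m'$, and let $g_I=m'^{-1/2}\sum_{a\in I}E_a$. There are at most $n^m$ such sets. By (C1) and a union bound, w.o.p., for all $I$ and $k$,
\[
\big||g_I|_2^2-p\big|\leq C\big(\sqrt{pm\log n}+m\log n\big)\qquad\text{and}\qquad|\langle g_I,\mu_k\rangle|\leq CR\sqrt{m\log n}.
\]
The centers are almost orthogonal by (C1). So the assumption on $R$ gives, uniformly in $I$,
\[
\frac1{m'}\Big|\sum_{a\in I}X_a\Big|_2^2=p+m'R^2\Big(\sum_{k=1}^Kx_k(I)^2+o(1)\Big).
\]
Repeat $K$ times the following step: among the remaining points, select and remove a set $I$ that maximizes the left-hand side. As long as some $G_k$ with $k\in[K]$ has $m'$ remaining points, the selected set has all but $o(m)$ of its points in a single such cluster. We say that this cluster is selected. It cannot be selected twice, since $\delta<1/3$.

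These steps remove only $o(n)$ points from clusters other than the selected ones. So only $o(K)$ unselected clusters fall below $m'$ points, and $(1-o(1))K$ clusters are selected. The accuracy is at least $(1-\delta)(1-\pi)-o(1)$. Letting $\delta\to0$ slowly concludes the proof. \qed

\section{Gaussian and random matrix controls}\label{app:facts}

\begin{enumerate}
\item[(C1)] For $x\geq0$, $\P[|\chi_p^2-p|\geq2\sqrt{px}+2x]\leq2e^{-x}$ \cite{lm}. For independent uniform unit vectors of $\R^p$, the inner product exceeds $x$ in absolute value with probability at most $2e^{-px^2/2}$. In particular, w.o.p.\ $\big||\mu_k|_2^2-R^2\big|\leq\eta R^2$ and $|\langle\mu_k,\mu_l\rangle|\leq\eta|\mu_k|_2|\mu_l|_2$ for all distinct $k,l\in[K]$.

\item[(C2)] The total variation distance between $\cN(x,\sigma^2I)$ and $\cN(0,\sigma^2I)$ is at most $|x|_2/\sigma$.

\item[(C3)] Let $H$ be an $L\times L$ matrix with independent centered entries, bounded by $1$ and with variances at most $\sigma^2$. Then
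\[
\P[|H|_{op}\geq h]\leq2L\exp\Big(-\frac{h^2/2}{L\sigma^2+h/3}\Big).
\]
This is the matrix Bernstein inequality \cite[Theorem 1.6]{tropp}.

\item[(C4)] For independent symmetric $K\times K$ random matrices $S_i$, with $K\geq2$,
\[
\E\Big|\sum_i(S_i-\E S_i)\Big|_{op}^2\leq C\log K\,\Big|\sum_i\E S_i^2\Big|_{op}+C\log^2K\;\E\max_i|S_i|_{op}^2 .
\]
This follows from \cite[Theorem I]{tropp2} by symmetrization.

\item[(C5)] The singular values of a standard $p\times K$ matrix lie within $\sqrt K+x$ of $\sqrt p$, with probability at least $1-2e^{-x^2/2}$. Consider also $n_1\geq p$ i.i.d.\ vectors of $\R^p$ whose unit projections have subgaussian norm at most $\kappa$. Their empirical second moment is within $C\kappa^2\sqrt{p/n_1}$ of its expectation in operator norm, with probability at least $1-2e^{-p}$. See \cite[Corollary 5.35 and Remark 5.40]{versh}.

\item[(C6)] Suppose that a class of sets has at most $\mathcal S$ traces on any $n$ points. For $n$ i.i.d.\ observations, the expected maximum deviation between empirical and true probabilities over the class is at most $C\sqrt{\log(2\mathcal S)/n}$. This is the Vapnik--Chervonenkis inequality.
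\end{enumerate}

\end{document}
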